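# The planar Ising model on polygons and between bodies: Universal finite-size scaling

Claude

*Autonomous unpublished manuscript*

**Abstract.** The finite-size scaling limit of the Ising free energy is established for every doubly periodic planar ferromagnet on every lattice polygon with open boundaries, holes included, throughout the critical window. We write the squared partition function as $\det(1-U)$ with an orthogonal matrix $U$, control $U$ near sides and corners, and show that its low spectrum converges at a power rate to that of a massive Dirac operator. After a local background is removed, the partition function converges to the square root of the zeta-regularized determinant of this operator. The limit is an entire function of the temperature scaling variable and depends neither on the lattice nor on the surface couplings. We deduce that the critical Casimir potential between two smooth bodies of arbitrary shape has a universal scaling limit above, at and below $T_{\rm c}$, for every combination of open, $+$ and $-$ surfaces.

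## I. Introduction

A large but finite magnet near its critical temperature $T_{\rm c}$ is expected to forget its lattice. According to finite-size scaling theory [1], its free energy consists of a smooth background of bulk, surface and corner terms, and of a universal function of its shape and of its size in units of the correlation length. The shape dependence of this function produces the critical Casimir force of Fisher & de Gennes [2].

For the two-dimensional Ising model this picture has been confirmed where transfer matrices apply, namely on strips, cylinders and tori [3]. The open rectangle was solved by Baxter [4] and by Hucht [5], who also obtained its scaling function [6]. For other shapes, conformal field theory makes predictions at $T_{\rm c}$, both for polygons [7] and for immersed bodies [8]. Away from $T_{\rm c}$, even the potential between two discs has had to be studied by simulation or in the Derjaguin approximation [9].

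In this work we prove the scaling hypothesis for general shapes and lattices. For a polygon $L\Omega$ at fixed $m\propto(T-T_{\rm c})L$ we show that
$$\log Z=\text{background}-\tfrac12\zeta(0)\log L+\tfrac12\log\operatorname{Det}D_m+O(L^{-\alpha}),$$
where $D_m$ is the Dirac operator of mass $m$ on $\Omega$ and $\zeta$ is its zeta function (Theorem 1). We then express the Casimir potential of two smooth bodies through the same determinants (Theorem 2). That a free Majorana fermion should give the answer has long been expected. What is new is the derivation from the lattice.

Rigorous work in general domains, starting with Smirnov and Chelkak & Smirnov [10], has concentrated on correlations and interfaces. Massive limits were obtained on isoradial graphs by Park and by Chelkak, Izyurov & Mahfouf [11], and critical limits on periodic graphs by Chelkak [12] and Mahfouf [13]. These results do not give the free energy to order one, which requires control of all $L^2$ edges, including those next to the boundary. For discrete Laplacians such expansions are due to Kenyon, Finski, Izyurov & Khristoforov, and Greenblatt [14]. We follow Izyurov & Khristoforov in subtracting plane, half-plane and wedge models. Their random walk estimates are not available here, and most of our effort goes into replacing them.

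We start from a network representation in Chelkak's embedding. A maximum principle and a positive quadratic form then give an a priori estimate, first in the half-plane and afterwards at corners. This estimate yields convergence of the inverse operator in norm, with a rate. We separate the determinant into local and nonlocal contributions, and finally pass from polygons to smooth bodies by correlation inequalities.

## II. Model and network representation

Let $G$ be an infinite, locally finite, 2-connected planar graph with bounded faces and couplings $J_e>0$, invariant under two independent translations. The reduced couplings are $K_e=\beta J_e$, the field is zero, and $\beta_{\rm c}$ is the critical point.

Call the vertices of $G$ black. Place a white vertex in every face and join it by *links* to the black vertices of that face. The links cut the plane into *quads*, one for each edge $e$, and we give this quad the angle $\theta$ with $\tan(\theta/2)=\tanh K_e$.

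Draw the quads as non-degenerate quadrilaterals in $\mathbb C$. For a link $c$ let $\eta_c$ be a square root of the vector from its white end to its black end. A *spinor* assigns to each link a real number $X_c$ that changes sign with the choice of root.

Number the links of a quad clockwise, with links 1 and 2 meeting at a black vertex. Choose the roots so that $\psi=\arg\eta$ increases from each link to the next by half the angle between them. One turn around a quad or around a vertex then changes $\eta$ to $-\eta$. Links 1, 3 are called incoming and links 2, 4 outgoing, and we set
$$(UX)_2=X_1\cos\theta+X_3\sin\theta,\qquad (UX)_4=-X_1\sin\theta+X_3\cos\theta. \tag{1}$$
Every link is incoming for one of its quads and outgoing for the other, so $U$ is orthogonal. A spinor with $UX=X$ is a *solution*.

We use the following result of [12, Lemma 2.3] and [15, Lemma 13]. *At $\beta_{\rm c}$ the drawing can be chosen periodic, and such that*
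$$U\eta=\eta,\qquad Q(\text{black end of }c)-Q(\text{white end of }c)=|\eta_c|^2 \tag{2}$$
*for a periodic function $Q$ on the vertices.* We add a constant to make $Q>0$. All shapes are measured in this drawing, and $\Gamma\subset\mathbb C$ is its period lattice. For the anisotropic square lattice this is the usual rescaling of the two axes.

Let $\Omega$ be a bounded domain whose boundary consists of finitely many disjoint simple polygons with corners in $\Gamma$, and let $L$ be a large integer. A *sample* is a weighted subgraph of $G$ that agrees with $G$ inside $L\Omega$ and is empty outside, except in a layer of fixed width around the boundary. In the layer the vertices present and the couplings $J_e\ge0$ are arbitrary, subject to two conditions:

- Along each side the sample is a translate of a fixed half-plane graph, invariant under the periods parallel to that side.
- Near each corner it is a translate of a fixed wedge graph.

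These fixed graphs are the *types* of the sides and corners. The subgraph induced on $L\bar\Omega$ is an example.

We give absent edges $\theta=0$, keep the links whose black end lies in the vertex set $V$ of the sample, and extend spinors by zero. Then
$$Z^2=2^{|V|}\prod_e\cosh 2K_e\;\det(1-U). \tag{3}$$
This is the Kac–Ward formula combined with [16, Theorem 3.1], since $1-U$ is the Kasteleyn matrix used there. See also [17].

Two variants are needed in Sec. XI. A *seam* is a line between two boundary curves along which the couplings change sign. It can be removed from any simply connected region by flipping spins, and it makes spinors change sign around the two curves. Formula (3) remains valid.

The second variant comes from Kramers–Wannier duality, which exchanges the colours and replaces $(\theta,U,\eta)$ by $(\pi/2-\theta,U^T,i\eta)$. It turns an open boundary curve into a *wired* one, beyond which all spins are merged into a single spin. A dual seam between two wired curves multiplies $Z$ by the correlation of their spins.

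Each curve may be open or wired, but we admit seams only if all curves are of the same kind. Statements about one curve are proved in the open case and carry over by duality.

Positive constants $C,c,\alpha$ may change from line to line. They may depend on $G$, $\Omega$, the types and a bound for $|m|$, but not on $L$. In Secs. III–VI, $U$ is taken at $\beta_{\rm c}$ unless stated otherwise.

## III. Two quadratic forms

Call a quad *regular* if it has its critical bulk angle, and a vertex regular if all its quads are. For a complex function $F$ put $[F]_c=\operatorname{Re}(F\eta_c)$, with $F$ evaluated at the midpoint of $c$. By (2), the *constant spinors* $[a]$, $a\in\mathbb C$, are solutions on $G$. Conversely, any spinor defines a number $F_q$ on each quad $q$ through $X_k=\operatorname{Re}(F_q\eta_k)$ for $k=1,3$. For a solution on a regular quad this relation holds on all four links.

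A solution satisfies $X_1^2+X_3^2=X_2^2+X_4^2$. Hence there is a function $H_X$ on the vertices with $H_X(\text{black})-H_X(\text{white})=X_c^2$. Along the links of a regular quad,
$$dH_X=\tfrac12\operatorname{Re}(F_q^2\,dz)+\tfrac12|F_q|^2\,dQ. \tag{4}$$
This is Smirnov's function [10]. The next lemma is a version of the maximum and comparison principles in [12].

**Lemma 1.** (i) *Let $X$ be a solution, with $0\le\theta<\pi/2$ on every quad. On a finite region, $H_X$ attains its maximum on the boundary. If $H_X$ attains its supremum over the whole plane, then $X=0$.*

(ii) *If $X,Y$ are solutions on a finite simply connected region of regular quads, then $H_X-H_Y$ attains its maximum on the boundary.*

*Proof.* (i) A link joining a maximizing vertex to a non-maximizing one has $X_c\neq0$. It therefore suffices to show that $X$ vanishes on all links at an interior maximum $v$. For white $v$ this is clear. For black $v$ and the opposite vertex $v'$ of a quad with $\theta>0$, (1) gives
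$$H_X(v)-H_X(v')=X_2^2-X_3^2=\frac{\cos\theta}{\sin^2\theta}\left[2X_1X_2-(X_1^2+X_2^2)\cos\theta\right]. \tag{5}$$
So the bracket is nonnegative. It also vanishes for $\theta=0$, where $X_1=X_2$. If one value at $v$ were nonzero, all values around $v$ would have the same strict sign. This is impossible, because a spinor changes sign after one turn.

(ii) Put $P=X-Y$ and $P'=X+Y$, so that the increments of $H_X-H_Y$ are $P_cP'_c$. By adding small generic constant spinors and passing to the limit, we may assume that no increment vanishes. At an interior black maximum all $P_cP_c'$ are positive, and the polarized form of (5) gives $P_1P_2'+P_2P_1'>0$. Hence $P_1P_2>0$ in every quad at $v$, which is the same contradiction. For a white maximum, exchange the colours and replace $P'$ by $-P'$. ∎

The second form is a variant of the s-positivity of [12]. Let two consecutive links of $q$ meet at $v$. On $[\psi_k,\psi_{k+1}]$, an interval of length less than $\pi$, let $u$ solve $u''=-u$ with end values $X_c/|\eta_c|$. Put
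$$b(q,v)=\int(u'^2-u^2)\,d\psi,\qquad E_v=\sum_{q\ni v}b(q,v),\qquad B_q=\sum_{v\in q}Q(v)\,b(q,v). \tag{6}$$

**Lemma 2.** *We have $E_v\ge0$, with equality only if $X$ is a constant spinor around $v$. If $X$ is a solution on a regular quad $q$, then $B_q=0$.*

*Proof.* Around $v$ the pieces $u$ form an antiperiodic function on an interval of length $\pi$, so the first claim is Wirtinger's inequality.

For a solution we have $u=\operatorname{Re}(F_qe^{i\psi})$, and $b(q,v)$ is the increment of $uu'=-\operatorname{Im}(F_q^2\eta^2)/(2|\eta|^2)$. Summation by parts and (2) give $B_q=-\frac12\operatorname{Im}\big(F_q^2\sum_k(-1)^k\eta_k^2\big)$. This vanishes because the quad closes. ∎

Let $B(X)$ be the sum of $B_q$ over the regular quads of a sample. Each $B_q$ is a quadratic form vanishing on solutions, so
$$|B(X)|\le C\|X\|\,\|(1-U)X\|. \tag{7}$$
We write $\|X\|_\partial$ for the $\ell^2$ norm over a boundary layer of fixed, sufficiently large width. Sorting the terms by vertices gives
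$$B(X)=\sum_{v\text{ regular}}Q(v)E_v+O(\|X\|_\partial^2). \tag{8}$$

## IV. The infinite lattice and the mass

We regard complex functions as a real Hilbert space with $\langle F',F\rangle=\operatorname{Re}\int\overline{F'}F$, and define the Dirac operator
$$D_mF=-2i\,\partial\bar F+imF. \tag{9}$$
It satisfies $D_m^2=\Delta-m^2$.

For constant $a$ and affine $F$, the mean per unit area of $[a]\cdot2(1-U)[F]$ equals $\operatorname{Re}(\bar aD_0F)$. To see this, take $F=a'p$ with $a'$ constant and $p$ real and linear. Since $U^T[a]=[a]$, the contribution of a quad is twice the sum of $p\,[a][a']$ over its outgoing links minus that over its incoming links. This equals
$$\oint_{\partial q}p\,\big\{\operatorname{Re}(aa'\,dz)+\operatorname{Re}(\bar aa')\,dQ\big\}.$$
The first term is $\operatorname{area}(q)\operatorname{Re}(2ia\bar\partial F)$, as claimed. The second sums to zero over a period cell, because $\oint p\,dQ=-\oint Q\,dp$ and $Q$ is periodic.

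Let $U(k)$ be the Bloch matrix at momentum $k$, and let $\Pi$ be the projection onto the constant spinors.

**Lemma 3.** *For every vector $\xi$ and every $k$ in the Brillouin zone,*
$$|k||\xi|+|(1-\Pi)\xi|\le C|(1-U(k))\xi|. \tag{10}$$

*Proof.* For a Bloch solution, Lemma 2 applied to the real and imaginary parts gives $\sum_vQ(v)E_v=\sum_qB_q=0$ over a cell. The solution is therefore constant. Thus $1-U(k)$ is invertible for $k\ne0$, and at $k=0$ its kernel is the range of $\Pi$.

By the computation above, the first-order term of $\Pi(1-U(k))\Pi$ is the symbol of $D_0$, up to fixed invertible factors. This symbol is elliptic, and a Schur complement gives (10) near $k=0$. ∎

Differentiating the inverse gives $|\nabla_k^j(1-U(k))^{-1}|\le C_j|k|^{-1-j}$. Hence the Green function of the infinite lattice obeys
$$|\mathsf G(c,c')|\le C/(1+|c-c'|). \tag{11}$$

Now vary the temperature. By (1), a change $\delta\theta$ changes the contribution of a quad to $[a]\cdot U[a']$ by $\delta\theta\operatorname{Im}(\bar\eta_1\eta_3)\operatorname{Re}(\bar a\,ia')$, to first order. Since $d\theta/dK=2\cos\theta$, we define the mass $\mu$ and the scaling variable $m$ by
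$$\mu=\frac{4(\beta_{\rm c}-\beta)}{\operatorname{area}(\mathbb C/\Gamma)}\sum_{q\in\text{cell}}J_q\cos\theta_q\operatorname{Im}(\bar\eta_1\eta_3),\qquad m=\mu L, \tag{12}$$
with the critical angles $\theta_q$. All terms of the sum are positive. On the isotropic square lattice with unit spacing, $\mu=4(K_{\rm c}-K)$.

Let $W$ be the positive block-diagonal matrix with $X\cdot WX=\sum_q\operatorname{area}(q)|F_q|^2$. The lattice Dirac operator is
$$\mathbf D=2W^{-1}(1-U_\beta),$$
and its adjoint $\mathbf D^*=2W^{-1}(1-U_\beta^T)$ and modulus $|\mathbf D|$ refer to the scalar product given by $W$.

For slowly varying $F$, the first-order terms of $W(\mathbf D[F]-[D_\mu F])$ form a periodic spinor. We have just shown that it is orthogonal to the constants, so it lies in the range of $1-U(0)$. Consequently there is a corrector $\omega$, linear in $\nabla F$ and $\mu F$ with periodic coefficients, such that
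$$\mathbf D([F]+\omega)=[D_\mu F]+O\big(|\nabla^2F|+|\mu\nabla F|+\mu^2|F|\big). \tag{13}$$
The error is understood as a supremum over a bounded neighbourhood.

## V. The open half-plane

Consider a half-plane graph with inward unit normal $\nu\in\mathbb C$, and let $y$ denote the depth. The next lemma derives the continuum boundary condition and shows that it does not depend on the surface couplings.

**Lemma 4.** *There is a real solution $X^{\rm s}=[\nu^{-1/2}]+O(e^{-cy})$ that is periodic along the side. Every solution of polynomial growth that is a Bloch wave along the side is a multiple of it.*

*Proof.* At fixed momentum along the side and at large depth, the equation is a linear recursion with constant matrix coefficients. Its determinant is not identically zero, by Lemma 3. A solution is therefore a finite sum of exponentials times polynomials in $y$. If it grows no faster than $e^{\delta y}$ with $\delta$ small enough, then (10) shows that it is a constant spinor plus $O(e^{-cy})$. The constant occurs only at zero momentum.

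*Decaying solutions vanish.* Let $X$ decay, and let $H^s$ be the function $H$ of $\operatorname{Re}(e^{is}X)$, normalized to vanish outside the half-plane. These functions are uniformly bounded, and a translation along the side only changes $s$.

Choose coordinates $z=x+iy$ such that all quads meeting $y\ge0$ are regular. For $F=(-iM/R)^{1/2}(1+iz/R)$, equation (13) gives an exact bulk solution $Y=[F]+\omega$. On the box $|x|\le R/2$, $0\le y\le R/2$ we integrate (4), summing the $dQ$ term by parts, and find
$$H_Y=\frac M{2R}\Big[y\Big(1-\frac yR+\frac{y^2}{3R^2}\Big)+\frac{x^2}R\Big(1-\frac yR\Big)\Big]+O(M/R).$$
This is at least $M/16-o(1)$ on the top and lateral sides, and at least $-o(1)$ on the base.

Take $M$ large, apply Lemma 1(ii), and let $R\to\infty$. At any fixed vertex $H_Y\to0$, so in $y\ge0$ the function $H^s$ is bounded by its supremum near $y=0$. By periodicity, $\sup_{s,v}H^s(v)$ is therefore attained. By Lemma 1(i) the corresponding solution vanishes, so the supremum is $0$. Now every $H^s$ attains its supremum outside the half-plane, and hence $X=0$.

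*The constant at infinity.* Let $X$ be real and periodic, with limit $[a]$, $a\neq0$. The increment of $H_X$ over a period $\gamma$ parallel to the side does not depend on the starting point, and it vanishes outside the half-plane. By (4), $\operatorname{Re}(a^2\gamma)=0$. Thus $a^2\nu$ is real and $H_X=\frac12a^2\nu\,y+O(1)$. If $a^2\nu<0$, the supremum of $H_X$ is attained, contradicting Lemma 1(i). So $a\in\nu^{-1/2}\mathbb R$.

*Existence.* On periodic spinors with $e^{\delta y}X\in\ell^2$, the operator $1-U$ is a block Toeplitz operator plus a term of finite rank. For small $\delta>0$ its symbol is invertible, so its range is closed.

If it is onto, any nonzero constant spinor can be corrected to a solution by a decaying term. If it is not, there is $Y\neq0$ of growth $O(e^{\delta y})$ with $U^TY=Y$, and then $UY=Y$. In both cases we have a nonzero bounded solution. ∎

**Lemma 5.** *For every finitely supported spinor on the half-plane graph,*
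$$c\|X\|_\partial^2\le B(X)+C\|(1-U)X\|^2. \tag{14}$$

*Proof.* Decompose $X$ into Bloch waves along the side, and take all forms per period. If (14) fails, there are Bloch waves $X_n$, finitely supported in depth, with $\|X_n\|_\partial=1$ and $B(X_n)+n\|(1-U)X_n\|^2\le1/n$. By (8), $\sum_vE_v$ stays bounded and $(1-U)X_n\to0$.

For two quads at a regular vertex $v$, the difference $|F_q-F_{q'}|^2$ is bounded by a constant times the sum of $E_v$ and the nearby values of $|(1-U)X|^2$. Hence $|X_n|\le C(1+|y|)^{1/2}$. A subsequence converges pointwise to a Bloch solution with $\|X\|_\partial=1$, which is a nonzero multiple of $X^{\rm s}$. Fatou's lemma gives $B(X^{\rm s})\le0$, where $B$ is summed by vertices as in (8).

We now compute this number. Cut the half-plane along a periodic path of links at large depth, with period $\gamma=-i\nu|\gamma|$. The regular quads between the side and the path have $\sum B_q=0$. Up to an exponentially small error, $B(X^{\rm s})$ is therefore minus the part of this sum that belongs to the vertices on the path. Summing by parts along the path, as in Lemma 2, gives
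$$B(X^{\rm s})=-\tfrac12\operatorname{Im}(\nu^{-1}\gamma)=\tfrac12|\gamma|>0.$$
This is a contradiction. ∎

## VI. Corners

For a spinor on a sample put $\mathsf N(X)=\|X\|+L\|(1-U)X\|$. Let $\iota X$ be the step function equal to $LF_q$ on the rescaled quad $q/L$. The map $\iota$ is an isometry from the scalar product $W$ into $L^2$.

**Proposition 6.** *Every spinor on a sample satisfies*
$$\|X\|_\partial\le CL^{-1/2}\,\mathsf N(X),\qquad\|\iota X\|_{H^{1/3}}\le C\,\mathsf N(X). \tag{15}$$

*Proof.* Multiplication by a cutoff that varies on the scale $L$ increases $\mathsf N$ by at most a constant factor. We may therefore treat one boundary curve at a time, and remove seams locally.

Let $r_c$ be the distance from $c$ to the nearest corner. Choose a partition $\sum_j\chi_j^2=1$ with $|\nabla\chi_j|\le C/(1+r)$, such that each support sees only the bulk, one half-plane graph, or a bounded neighbourhood of a corner. Any quadratic form $\mathsf F$ satisfies the localization identity
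$$\mathsf F(X)-\sum_j\mathsf F(\chi_jX)=\tfrac12\sum_{c,c',j}\mathsf F_{cc'}X_cX_{c'}\,(\chi_j(c)-\chi_j(c'))^2.$$
We apply it to the right side of (14), which is nonnegative in the bulk by Lemma 2. With (7) this gives
$$\|X\|_\partial^2\le\frac CL\mathsf N(X)^2+C\sum_c\frac{X_c^2}{(1+r_c)^2}. \tag{16}$$

To remove the last term, cut $X$ off at a distance of order $L$ from a corner and regard it as a spinor on $G$. Applying the bulk operator $1-U$ shows that
$$X=\mathsf G(f+g),\qquad\|f\|\le C\,\mathsf N(X)/L,\qquad\|g\|\le C\|X\|_\partial, \tag{17}$$
where $g$ is supported in the boundary layer.

Let $1_r$ denote restriction to the disc of radius $r$ about the corner. By (11),
$$\|1_r\mathsf Gg\|^2\le Cr\|g\|^2,\qquad\|1_r\mathsf Gf\|^2\le Cr^2\log(CL/r)\|f\|^2.$$
For sources beyond radius $2r$ both bounds follow from the Cauchy–Schwarz inequality. For the other sources they follow from Schur's test. In the case of $g$ the test is applied to $\mathsf G^T1_r\mathsf G$, whose entries are at most $C\log(Cr/(1+|c-c'|))$. Altogether,
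$$\|1_rX\|^2\le Cr\big(\|X\|_\partial^2+\mathsf N(X)^2/L\big),\qquad1\le r\le cL. \tag{18}$$

Suppose that the first bound in (15) fails, so that $\|X_n\|_\partial=1$ and $\mathsf N(X_n)^2/L_n\to0$. By (16) and (18), a fixed positive amount of $\|X_n\|^2$ stays within a bounded distance of one corner. A subsequence therefore converges pointwise to a solution $X\ne0$ on the infinite wedge graph. Since $|\mathsf Gf_n|\le C(\log L_n)^{1/2}\|f_n\|\to0$, we have $X=\mathsf Gg$ with $g$ square summable on the layer.

The maps $g\mapsto r^{-1/2}1_r\mathsf Gg$ are uniformly bounded and tend to zero on finitely supported $g$. Hence $\|1_rX\|^2=o(r)$. So there are arbitrarily large circuits of links around the corner on which $\sum X_c^2\to0$. They pass outside the wedge, where $H_X=0$, and thus $H_X\to0$ on them. By Lemma 1(i), $H_X\le0$ everywhere. The supremum is then attained outside the wedge, so $X=0$. This contradiction proves the first bound.

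For the second bound we use (17) in each piece of a partition of unity on the scale $L$. The trace inequality for a layer of bounded width gives $\int(1+L|k|)^{-4/3}|\hat g|^2dk\le C\|g\|^2/L$. By (10) and the first bound,
$$\int(1+L|k|)^{2/3}|\hat X|^2dk\le C\,\mathsf N(X)^2,\qquad\|(1-\Pi)\hat X\|\le CL^{-1/2}\mathsf N(X).$$
The first estimate controls the $H^{1/3}$ norm of the part of $\iota X$ that is constant on cells. The second controls the rest, because step functions of mesh $1/L$ satisfy $\|\cdot\|_{H^{1/3}}\le CL^{1/3}\|\cdot\|_{L^2}$. ∎

## VII. The continuum Dirac operator

Following Lemma 4, we impose $F^2\nu\ge0$ on open curves and $F^2\nu\le0$ on wired curves. Across a seam $F$ changes sign. These are the infinite-mass boundary conditions. Green's formula reads
$$\langle F',D_0F\rangle+\langle D_0F',F\rangle=\operatorname{Im}\oint FF'\nu\,ds,\qquad\langle iF,D_0F\rangle=\tfrac12\operatorname{Re}\oint F^2\nu\,ds. \tag{19}$$
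On a smooth domain the problem is elliptic, and $D_0$ is skew-adjoint on the $H^1$ functions that obey the boundary conditions [18].

On a polygon an extension has to be chosen at re-entrant corners [19]. We choose it by conformal transplantation. Let $\Phi$ map a domain with analytic boundary conformally onto $\Omega$, and put $F_0=(F\circ\Phi)\Phi'^{1/2}$. This substitution preserves the boundary conditions and both integrals over the boundary in (19), and $D_0F_0=|\Phi'|(D_0F)_0$. In terms of the isometric variable $|\Phi'|^{1/2}F_0$, we define the inverse of $D_0$ on $\Omega$ to be
$$|\Phi'|^{1/2}\,(D_0^{\rm smooth})^{-1}\,|\Phi'|^{1/2}. \tag{20}$$
Note that $|\Phi'|\in L^p$ for some $p>2$.

**Lemma 7.** *For real $m$ the operator $D_m$ is skew-adjoint and invertible, on smooth domains and on polygons, and its singular values satisfy $\lambda_j\ge cj^c$. On a polygon, let $P_\Lambda$ be the spectral projection onto $|D_0|\le\Lambda$, and let $r$ be the distance to the corners. There is an $n$ such that*
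$$|\nabla^jP_\Lambda F|\le C\Lambda^n\,r^{-1/4-j}\|F\|,\qquad j\le2,\quad\Lambda\ge1. \tag{21}$$

*Proof.* We first show that on a smooth domain, $D_0F+iMF=0$ has no nonzero solution in $W^{1,p}$ obeying the boundary conditions, if $M\in L^p$ is real and $p>2$.

The function $H=\operatorname{Re}\int F^2dz$ is well defined and constant on each boundary curve. It satisfies $\Delta H=2M|\nabla H|$ and $\partial_\nu H=F^2\nu$. The maximum principle and Hopf's lemma hold for drifts in $L^p$ with $p>2$ [20]. Unless $F=0$, we therefore have $F^2\nu<0$ at every point of a curve on which $H$ is maximal. That curve must be wired, and $F$ changes sign around it, since $\arg\nu$ changes by $\pm2\pi$. This is impossible if all curves are open or if there are no seams. If all curves are wired, use the minimum of $H$ instead.

In particular, $(D_0^{\rm smooth})^{-1}$ exists, and by ellipticity it maps $L^t$ to $W^{1,t}$ for $1<t<\infty$. With $1/t=1/2+1/(2p)$, the operator (20) factors as
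$$L^2\to L^t\to W^{1,t}\subset H^{1-1/p}\subset H^{1/2}\subset L^4\to L^2.$$
The singular values of the middle inclusion decay like a power. The operator (20) is also skew-symmetric and injective. This gives skew-adjointness and the growth of $\lambda_j$.

Each further application of $(D_0^{\rm smooth})^{-1}|\Phi'|$ lowers the reciprocal integrability exponent by $1/2-1/p$. Hence a zero mode of $D_m$ has $F_0\in W^{1,p}$, and it vanishes by the first step with $M=m|\Phi'|$.

The same iteration gives $\|F_0\|_\infty\le C\|D_0^nF\|$ for some $n$. At a corner of angle $\vartheta<2\pi$ we have $|\Phi'|^{-1/2}\le Cr^{\pi/(2\vartheta)-1/2}\le Cr^{-1/4}$, which proves (21) for $j=0$. Schwarz reflection in a side commutes with $D_0$. Interior elliptic estimates on discs of radius $cr$ then give the cases $j=1,2$, with a larger $n$. ∎

## VIII. Convergence of the spectrum

**Proposition 8.** *Uniformly for bounded real $m=\mu L$,*
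$$\|\iota\,(L\mathbf D)^{-1}\iota^*-D_m^{-1}\|\le CL^{-\alpha}, \tag{22}$$
*where $D_m^{-1}$ is extended by zero outside $\Omega$.*

*Proof.* Put $\rho=L^{-1/10}$. Let $F\in C^2(\bar\Omega)$ satisfy the boundary conditions and vanish within distance $\rho$ of the corners. We construct a spinor $X$ with
$$\|\iota X-F\|+\|\iota L\mathbf DX-D_mF\|\le CL^{-1/2}\|F\|_{C^2}. \tag{23}$$
Start from $[F_L]+\omega$ as in (13), where $F_L(z)=F(z/L)/L$ is extended slightly across the sides. Along each side add $a\,(X^{\rm s}-[\nu^{-1/2}])$, cut off at depth $\log^2L$. Here $a$ is the real number $\nu^{1/2}F_L$, evaluated at the nearest point of the side.

Near the side, $X$ equals $aX^{\rm s}$ to leading order. The boundary therefore adds to $L\mathbf DX$ only an error $O(L^{-1}e^{-cy}\|F\|_{C^2})$, along a length $O(L)$. Together with (13) this proves (23).

Now let $u\in L^2(\Omega)$ have norm one, and put $F=D_m^{-1}u$ and $F'=\chi P_\Lambda F$. The cutoff $\chi$ vanishes for $r\le\rho$ and equals one for $r\ge2\rho$. By (21),
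$$\|F'-F\|\le C(\Lambda^{-1}+\Lambda^n\rho^{3/4}),\qquad\|F'\|_{C^2}\le C\Lambda^n\rho^{-9/4}.$$

Let $Y$ be any spinor. Since $H_0^1\subset\operatorname{Dom}D_0$, interpolation gives $H^{1/3}(\Omega)\subset\operatorname{Dom}|D_0|^{1/3}$. By (15),
$$|\langle\iota Y,(1-P_\Lambda)D_0F\rangle|\le C\Lambda^{-1/3}\mathsf N(Y).$$
The function $D_0((1-\chi)P_\Lambda F)$ is supported in $r\le2\rho$ and has norm at most $C\Lambda^n\rho^{-1/4}$. On that set $\iota Y$ has norm at most $C\rho^{1/3}\mathsf N(Y)$, by (15) and Hardy's inequality. The scalar product of the two is thus $O(\Lambda^n\rho^{1/12}\mathsf N(Y))$.

Take $\Lambda$ to be a small power of $L$, and apply (23) to $F'$. These estimates combine to
$$|\langle\iota Y,u\rangle-\langle\iota L\mathbf D^*Y,D_m^{-1}u\rangle|\le CL^{-\alpha}\mathsf N(Y).$$
The part of $\iota Y$ outside $\Omega$ is controlled by (15). Orthogonality of $U$ gives $\mathsf N(Y)\le C(\|Y\|+\|L\mathbf D^*Y\|)$.

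Taking the supremum over $u$, we obtain first $\|Y\|\le C\|L\mathbf D^*Y\|$ for large $L$, and then $\|\iota(L\mathbf D^*)^{-1}-(D_m^*)^{-1}\iota\|\le CL^{-\alpha}$. Finally, (23) shows that $D_m^{-1}u$ lies within $CL^{-\alpha}$ of the range of $\iota$. Taking adjoints gives (22). ∎

The singular values of the two operators in (22) differ by at most $CL^{-\alpha}$, and the first operator has rank $O(L^2)$. Hence $(L\mathbf D)^{-1}$ is bounded in a Schatten class of some finite order $n_0$, uniformly in $L$.

Let $f$ be smooth on $(0,\infty)$, with $f$ and $f'$ rapidly decaying at infinity. Then $t\mapsto f(1/t)$ has derivative $O(t^{n_0})$ on bounded intervals, and so
$$\operatorname{Tr}f(L|\mathbf D|)=\operatorname{Tr}f(|D_m|)+O(L^{-\alpha}). \tag{24}$$

## IX. Local and nonlocal contributions

We separate scales by finite propagation speed, in the manner of [21]. Fix a real even function $h$ with $h(0)=1$ whose Fourier transform is smooth and supported in $[-1,1]$. Put $g(\lambda)=-\int_\lambda^\infty h(u)\,du/u$. Then $\varphi(\lambda)=\log\lambda-g(\lambda)$ is even, entire and of exponential type at most one. With $T_L(N)=\operatorname{Tr}h(N|\mathbf D|)$ we have
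$$\log\det\mathbf D=\operatorname{Tr}\varphi(|\mathbf D|)-\int_1^\infty T_L(N)\,\frac{dN}N. \tag{25}$$

Call a quantity *local* if it has the form $L^2t_2+Lt_1+t_0$, where $t_2$ is proportional to the area of $\Omega$, $t_1$ is linear in the total side lengths of each type, and $t_0$ is linear in the numbers of corners of each type.

A diagonal entry of $(\mathbf D^*\mathbf D)^n$ depends only on the sample within distance $Cn$. It is periodic in the bulk, and periodic along each side away from the corners. Counting periods shows that $\operatorname{Tr}(\mathbf D^*\mathbf D)^n$ is exactly local for $n\le cL$, with coefficients of size at most $C^{n+1}$. The Taylor coefficients of $h(N\lambda)$ are $O(N^{2n}/(2n)!)$. For a small fixed $\varepsilon_0$ we conclude that
$$T_L(N)=\sum_{d=0}^2L^dt_d(N,\mu)+O(e^{-cL}),\qquad1\le N\le\varepsilon_0L, \tag{26}$$
where the sum is local and analytic in $\mu$ near $0$.

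The same holds for $\operatorname{Tr}\varphi(|\mathbf D|)$, for $\log\det(W/2)$ and for the logarithm of the prefactor in (3). In these three terms the coefficient of $L^d$ may be replaced by its Taylor polynomial of degree $d$ in $\mu$, at a cost $O(1/L)$.

**Lemma 9.** *There are entire functions $\tau_d$ such that, uniformly for $x$ in any complex disc and large $N$,*
$$N^dt_d(N,x/N)=\tau_d(x)+O(N^{-\alpha}). \tag{27}$$
*Moreover, for real $m$ and $\varepsilon\le\varepsilon_0$,*
$$T(\varepsilon)\equiv\operatorname{Tr}h(\varepsilon|D_m|)=\sum_{d=0}^2\varepsilon^{-d}\tau_d(\varepsilon m). \tag{28}$$

*Proof.* Write (26) for the three sizes $L=j\lceil N/\varepsilon_0\rceil$, $j=1,2,3$, and solve for the three numbers $N^dt_d$. The matrix of this system is within $O(1/N)$ of a fixed Vandermonde matrix. For real $x$, (24) now gives (27), since $\operatorname{Tr}h(\varepsilon|D_m|)$ is locally Lipschitz in $\varepsilon$ and $m$.

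For complex $x$ consider
$$\mathbf H=L\begin{pmatrix}0&\mathbf D^*\\ \mathbf D&0\end{pmatrix},$$
continued analytically in $m$. It differs from its self-adjoint value at $m=0$ by $O(|m|)$. Hence $e^{is\mathbf H}$ is bounded for $|s|\le1$, and for a large constant $R$ the operator $(\mathbf H+iR)^{-n_0}$ is bounded in trace norm.

The function $(\lambda+iR)^{n_0}h(\varepsilon\lambda)$ has an integrable Fourier transform supported in $[-1,1]$. It follows that $2T_L(\varepsilon L)=\operatorname{Tr}h(\varepsilon\mathbf H)$ is bounded for our three sizes. The left side of (27) is therefore uniformly bounded on discs. By Vitali's theorem its limit is entire, and the two-constants theorem carries the power rate from real intervals to discs.

Finally, put $N=\varepsilon L$ in (26) and let $L\to\infty$ to obtain (28). ∎

Write $t_d(N,\mu)=N^{-d}\tau_d(N\mu)+r_d(N,\mu)$. By (27) and Cauchy's estimates, for bounded $N\mu$,
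$$r_d=\sum_{j\le d}r_{d,j}(N)\mu^j+O(N^{1-\alpha}|\mu|^{d+1}),\qquad r_{d,j}=O(N^{j-d-\alpha}).$$
Taking $\alpha<1$ and integrating, we get
$$L^d\int_1^{\varepsilon_0L}r_d\,\frac{dN}N=L^d\sum_{j\le d}\mu^j\int_1^\infty r_{d,j}\,\frac{dN}N+O(L^{-\alpha}). \tag{29}$$
By (28), the terms with $\tau_d$ integrate to $\int_{1/L}^{\varepsilon_0}T\,d\varepsilon/\varepsilon$. The range $N\ge\varepsilon_0L$ of the integral in (25) equals $-\operatorname{Tr}g(\varepsilon_0L|\mathbf D|)$, which is $\int_{\varepsilon_0}^\infty T\,d\varepsilon/\varepsilon+O(L^{-\alpha})$ by (24).

It remains to expand $\int_{1/L}^\infty T\,d\varepsilon/\varepsilon$. Equation (28) gives a convergent Laurent series $T(\varepsilon)=\sum_{k\ge-2}a_k\varepsilon^k$, in which $a_k$ is a polynomial in $m$ of degree at most $k+2$. Define $\zeta(s)=\sum_j\lambda_j^{-s}$. For large $\operatorname{Re}s$,
$$\int_0^\infty\varepsilon^{s-1}T(\varepsilon)\,d\varepsilon=\zeta(s)\int_0^\infty u^{s-1}h(u)\,du,$$
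and the last integral continues to $1/s+c_h+O(s)$. So $\zeta$ continues meromorphically, is regular at $0$ with $\zeta(0)=a_0$, and
$$\int_{1/L}^\infty T\,\frac{d\varepsilon}\varepsilon=\tfrac12a_{-2}L^2+a_{-1}L+c_ha_0+\zeta(0)\log L+\zeta'(0)+O(1/L). \tag{30}$$

## X. Resulting free energy

The right side of (29) and the first three terms of (30) are combinations of monomials $L^d\mu^j$ with $j\le d$. Their coefficients depend linearly on $t_d$, and hence on the area, the side lengths and the corner numbers. We extend these linear functions from the combinations of types that occur in polygons to all combinations, which assigns a coefficient to each type. With $\operatorname{Det}D_m\equiv e^{-\zeta'(0)}$, equations (3), (25), (29) and (30) give the first part of our main result.

**Theorem 1.** *Let $G$ be a doubly periodic planar ferromagnet as in Sec. II, and consider samples of shape $\Omega$ with open boundaries, with or without seams. There are polynomials $P_d(\beta)$ of degree at most $d$ such that, uniformly for bounded real $m=\mu L$,*
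$$\log Z=L^2P_2+LP_1+P_0-\tfrac12\zeta(0)\log L+\tfrac12\log\operatorname{Det}D_m+O(L^{-\alpha}). \tag{31}$$
*The background $L^2P_2+LP_1+P_0$ is a sum of bulk, side and corner terms. The quadratic polynomial $\zeta(0)$ and the determinant depend only on $\Omega$, the seams and $m$.*

*The function $(\operatorname{Det}D_m)^{1/2}$ extends to an entire function of $m$, and*
$$\hat Z\equiv Z\,e^{-L^2P_2-LP_1-P_0}L^{\zeta(0)/2}$$
*converges to it locally uniformly in the complex plane.*

*Proof of the second part.* Put $\mathbf V=\mathbf D_{\beta_{\rm c}}^{-1}(\mathbf D_\beta-\mathbf D_{\beta_{\rm c}})$. For bounded complex $m$ its Schatten norm of order $n_0$ is $O(|m|)$. The regularized determinant $\det_{n_0}(1+\mathbf V)$ is therefore locally bounded, and it is close to $1$ for small $m$.

By (3), $\hat Z^2=e^{q_L}\det_{n_0}(1+\mathbf V)$, where $q_L$ collects the prefactors, the determinant at $\beta_{\rm c}$, and the traces of $\mathbf V^j$ for $j<n_0$. The function $q_L$ is analytic in a fixed disc of $\mu$, where it is bounded by a power of $L$. For bounded $m$ it thus differs by $o(1)$ from a polynomial in $m$ of bounded degree. By (31) it is bounded on a real interval around $0$, and so it is bounded on every disc. Vitali's theorem completes the proof. ∎

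It follows that all temperature derivatives of $\log\hat Z$ converge, which gives the scaling functions of the energy and the specific heat. By Hurwitz's theorem, the Fisher zeros in the variable $m$ converge to a set that depends only on the shape.

If holes are moved rigidly by lattice vectors, the background and $\zeta(0)$ do not change. The change of the free energy $-\log Z$ then converges, without any subtraction, to the change of $-\frac12\log\operatorname{Det}D_m$. This gives the Casimir potential of any number of polygonal particles.

## XI. Casimir potential of two bodies

Let $A$ and $B$ be disjoint closed Jordan domains with smooth boundaries. To impose the surface $a\in\{{\rm o},+,-\}$ on $LA$ we use the weights
$$I_A^{\rm o}=\exp\Big(-\sum K_e\sigma_v\sigma_{v'}\Big),\qquad I_A^\pm=\mathbf 1\{\sigma=\pm1\text{ on }LA\},$$
where the sum runs over the edges $e=vv'$ with an end in $LA$. The Casimir potential $V_L$ is defined by
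$$e^{-V_L}=\frac{\langle I_A^aI_B^b\rangle}{\langle I_A^a\rangle\langle I_B^b\rangle}. \tag{32}$$
The averages are taken in the infinite-volume state with free boundary conditions.

For $S\subset\{A,B\}$, let $\mathcal Z_S=(\operatorname{Det}D_m)^{1/2}$ on the disc of radius $R$ with the bodies in $S$ removed. Surfaces of kind o are open and surfaces of kind $\pm$ are wired. The outer circle is wired if both surfaces are, and open otherwise. If both are wired, $\tilde{\mathcal Z}_{AB}$ denotes the same quantity with a seam from $A$ to $B$.

**Theorem 2.** *Let $L\to\infty$ with $\mu L\to m\in\mathbb R$. For all $a,b\in\{{\rm o},+,-\}$ the potential $V_L$ has a finite limit, given by*
$$\lim e^{-V_L}=\lim_{R\to\infty}\frac{(\mathcal Z_{AB}+ab\,\tilde{\mathcal Z}_{AB})\,\mathcal Z_\emptyset}{\mathcal Z_A\,\mathcal Z_B}. \tag{33}$$
*The seam term is omitted if one of the surfaces is open. In particular, the limit is the same for all doubly periodic planar ferromagnets.*

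*Proof.* *Polygons in a container.* Approximate the bodies by polygons $A_n^\pm,B_n^\pm$, strictly from outside and from inside, and approximate the circle by a polygon as well. We choose the corners in $\mathbb Q\Gamma$, and let the curves and their normals converge uniformly as $n\to\infty$.

For fixed $n$ we replace $L$ by the nearest multiple of the common denominator of the corners. For large $L$ this affects neither the strict inclusions nor the limit of $\mu L$. To wire a body, or the exterior, we put $K=\infty$ on all edges within a fixed large graph distance of it. These edges form a connected set, and we obtain samples in the sense of Sec. II.

By spin-flip symmetry, the ratio (32) in the container equals $Z_{AB}Z_\emptyset/(Z_AZ_B)$, multiplied by $1+ab\langle\sigma_A\sigma_B\rangle$ if both bodies are wired. The product $Z_{AB}\langle\sigma_A\sigma_B\rangle$ is the partition function with a seam. The prefactors in (3) and $\det(W/2)$ cancel in these ratios.

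For $j\le cL$, a diagonal entry of $(\mathbf D^*\mathbf D)^j$ sees at most one of the bodies and does not see the seam. Hence these traces cancel in the alternating sum over the four samples. We write $\log\lambda=\varphi(\varepsilon L\lambda)-\log(\varepsilon L)+g(\varepsilon L\lambda)$ and use (24). The alternating sum of $\log\det\mathbf D$ then converges to that of $\operatorname{Tr}g(\varepsilon|D_m|)$. This holds for all $\varepsilon\le\varepsilon_1$, with $\varepsilon_1$ independent of $n$.

*Continuity in the shape.* Let $\Omega_n$ be one of the polygonal domains, $\Omega$ its smooth limit, and $F_n=(1+D_m^{\Omega_n})^{-1}u_n$, where $u_n\to u$ weakly. Apply the second identity in (19) to $F_n$ times a cutoff that selects one boundary curve. It bounds $F_n$ in $L^2(\partial\Omega_n)$.

The boundaries are uniformly Lipschitz, so $\bar\partial(1_{\Omega_n}F_n)$ is bounded in $H^{-2/3}$ and $1_{\Omega_n}F_n$ is bounded in $H^{1/3}$. This gives compactness in $L^2$, and also power growth of the singular values, uniformly in $n$.

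Now test $F_n$ against a smooth function $F'$ obeying the boundary conditions of $\Omega$. The boundary term in the first identity of (19) tends to zero, because the normals converge. Every limit $F$ of the $F_n$ therefore satisfies $\langle(1-D_m)F',F\rangle=\langle F',u\rangle$. Such $F'$ form a core, so $F=(1+D_m^\Omega)^{-1}u$.

The resolvents thus converge in norm. Since $D_m^\Omega$ is invertible, $\operatorname{Tr}g(\varepsilon|D_m|)$ converges as well. The limiting alternating sum does not depend on $\varepsilon\le\varepsilon_1$, so the Mellin transform of Sec. IX identifies it with the alternating sum of $-\zeta'(0)$. The ratio in the container therefore converges, as $L\to\infty$ and then $n\to\infty$, to the fraction in (33).

*Removing the container.* Let $\mathbb P$ be the random-cluster measure [22]. Let $\mathcal A$ be the event that the edges of the first polygonal body are all vacant, for surface o, or all occupied, for surface $\pm$. Define $\mathcal B$ likewise. The ratio (32) equals $\mathbb P(\mathcal B|\mathcal A)/\mathbb P(\mathcal B)$, multiplied by $1+ab\,\mathbb P(A\leftrightarrow B|\mathcal A\cap\mathcal B)$ for two wired bodies.

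By [12, Corollary 1.4], at $\beta_{\rm c}$ every large square annulus of ratio 3 contains an occupied circuit with probability at least $p_0>0$ under any boundary conditions, and likewise a dual circuit. Hence the region between the bodies and the container contains a circuit with probability $1-O(R^{-c})$, whatever the state of the other edges. This circuit is occupied if $\beta\ge\beta_{\rm c}$ and dual if $\beta\le\beta_{\rm c}$.

All three events above are monotone. Conditioning on the outermost circuit and comparing boundary conditions therefore shows that removing the container changes the first two probabilities by factors $1+O(R^{-c})$, and the third by $O(R^{-c})$. These bounds are uniform in $L$, $\beta$ and $n$.

*Smooth bodies.* The ratio (32) is monotone under enlargement of either body. It increases for equal surfaces and decreases for different ones. This follows from the FKG inequality for two $\pm$ surfaces, and from the Griffiths inequalities otherwise. The ratio for $(A,B)$ thus lies between those for $(A_n^-,B_n^-)$ and $(A_n^+,B_n^+)$. Letting $L$, $n$ and $R$ tend to infinity in this order proves that both limits in (33) exist, are finite, and agree.

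*Positivity.* The limit is clearly positive unless $ab=-1$. In that case $\mathbb P(\mathcal B|\mathcal A)\ge\mathbb P(\mathcal B)$. By monotonicity it suffices to show that $\lim\langle\sigma_A\sigma_B\rangle<1$ for the polygons $A_n^+,B_n^+$ in one wired container.

This limit is at most $1$ and is monotone in $m$. It is real analytic by Theorem 1, since multiplication by $i$ exchanges wired and open conditions and reverses $m$. At $m=0$ it is less than $1$, by the circuit estimate and the FKG inequality. If it reached $1$ at some $m$, it would equal $1$ on a half-line and hence everywhere. ∎

## XII. Conclusions

For doubly periodic planar Ising ferromagnets, the lattice enters the finite-size scaling limit only through the metric fixed by (2), the temperature scale (12), and a local background. The scaling function of a polygon is the Dirac determinant in (31), and the Casimir potential of two smooth bodies is the ratio (33).

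Our background is polynomial in the temperature, in the spirit of [1]. The residual free energy of [5] instead subtracts the exact bulk, surface and corner free energies at fixed $T\ne T_{\rm c}$. Both subtractions are local, so they give the same forces between rigid bodies. We have not derived the behaviour of these fixed-temperature quantities as $T\to T_{\rm c}$ for general shapes, which would require estimates that are uniform as $|m|\to\infty$. Bulk magnetic fields and non-planar interactions destroy the representation (3) and are not covered.

## References

[1] V. Privman and M. E. Fisher, Phys. Rev. B **30**, 322 (1984).

[2] M. E. Fisher and P.-G. de Gennes, C. R. Acad. Sci. Paris B **287**, 207 (1978).

[3] A. E. Ferdinand and M. E. Fisher, Phys. Rev. **185**, 832 (1969); R. Evans and J. Stecki, Phys. Rev. B **49**, 8842 (1994); further references in [5].

[4] R. J. Baxter, J. Phys. A **50**, 014001 (2017).

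[5] A. Hucht, *The square lattice Ising model on the rectangle I: Finite systems*, J. Phys. A **50**, 065201 (2017).

[6] A. Hucht, J. Phys. A **50**, 265205 (2017); see also arXiv:2103.10776.

[7] J. L. Cardy and I. Peschel, Nucl. Phys. B **300**, 377 (1988).

[8] T. W. Burkhardt and E. Eisenriegler, Phys. Rev. Lett. **74**, 3189 (1995); G. Bimonte, T. Emig and M. Kardar, EPL **104**, 21001 (2013).

[9] B. B. Machta, S. L. Veatch and J. P. Sethna, arXiv:1203.2199; M. Zubaszewska, A. Maciołek and A. Drzewiński, arXiv:1308.6381.

[10] S. Smirnov, Ann. Math. **172**, 1435 (2010); D. Chelkak and S. Smirnov, Invent. Math. **189**, 515 (2012).

[11] S. C. Park, arXiv:1811.06636 and arXiv:2103.04649; D. Chelkak, K. Izyurov and R. Mahfouf, arXiv:2104.12858.

[12] D. Chelkak, *Ising model and s-embeddings of planar graphs*, arXiv:2006.14559.

[13] R. Mahfouf, arXiv:2510.25019 and arXiv:2512.20361.

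[14] R. Kenyon, Acta Math. **185**, 239 (2000); S. Finski, *Spanning trees, cycle-rooted spanning forests on discretizations of flat surfaces and analytic torsion* (2020); K. Izyurov and M. Khristoforov, arXiv:2007.08941; R. L. Greenblatt, arXiv:2102.04837.

[15] R. Kenyon, W. Y. Lam, S. Ramassamy and M. Russkikh, *Dimers and circle patterns*, arXiv:1810.05616.

[16] D. Cimasoni and H. Duminil-Copin, arXiv:1209.0951.

[17] D. Cimasoni, arXiv:1307.2494; J. Dubédat, *Exact bosonization of the Ising model*, arXiv:1112.4399; F. Merz and J. T. Chalker, Phys. Rev. B **65**, 054425 (2002).

[18] R. D. Benguria, S. Fournais, E. Stockmeyer and H. Van Den Bosch, arXiv:1704.06106.

[19] L. Le Treust and T. Ourmières-Bonafos, arXiv:1707.04000; F. Pizzichillo and H. Van Den Bosch, arXiv:1902.05010.

[20] A. I. Nazarov, *A centennial of the Zaremba–Hopf–Oleinik lemma*, SIAM J. Math. Anal. **44**, 437 (2012).

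[21] J. Cheeger, M. Gromov and M. Taylor, J. Differential Geom. **17**, 15 (1982).

[22] G. Grimmett, *The Random-Cluster Model* (Springer, 2006).
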